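\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Thrm}{Theorem}
\newtheorem*{ThrmA}{Theorem A}
\newtheorem*{ThrmB}{Theorem B}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Outline}{Outline}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hp}{\mathfrak{H}}
\renewcommand{\theenumi}{\roman{enumi}}

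\begin{document}

\title[Isospectrality and Commensurability]{Isospectrality and Commensurability for Covers of Triangle Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reid's question asks whether isospectral closed hyperbolic surfaces are commensurable. We show that they are if both cover triangle orbifolds, with at most finitely many commensurability classes as possible exceptions. For an infinite family of non-arithmetic triangle orbifolds we show more: a covering surface is commensurable with every closed hyperbolic surface which has the same set of geodesic lengths.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent In 1980 Marie-France Vign\'eras \cite{Vig} found closed hyperbolic surfaces which have the same Laplace spectrum without being isometric, and five years later Sunada \cite{Sun} gave a general method for producing such pairs. Both constructions yield \emph{commensurable} surfaces, that is, surfaces with isometric finite covers. For arithmetic surfaces this cannot be avoided \cite{Reid92}:

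\begin{Thrm}[Reid]
If two closed hyperbolic surfaces are isospectral and one of them is arithmetic, then they are commensurable.
\end{Thrm}

Whether this holds without arithmeticity is a well-known open problem, see \cite{Reid14}; we call it \emph{Reid's question}. The theorem has been refined and carried over to other arithmetic manifolds \cite{CHLR,PR,KM}. These results depend on the fact that an arithmetic commensurability class is determined by an algebraic group over a number field. At the other extreme, a generic surface is determined by its spectrum \cite{Wol}, and the proof depends on deforming the surface. In this article we answer Reid's question for surfaces which are in general neither arithmetic nor generic. All surfaces are connected and orientable.

For integers $p,q,r\ge2$ with $\frac1p+\frac1q+\frac1r<1$, let $T$ be the triangle in the hyperbolic plane $\Hp$ with angles $\frac\pi p,\frac\pi q,\frac\pi r$. The even products of the reflections in its sides form the \emph{triangle group} $\Delta(p,q,r)$, and $\Delta(p,q,r)\backslash\Hp$ is the \emph{triangle orbifold} of type $(p,q,r)$. The simplest of our statements is the following.

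\begin{Thrm}[consequence of Theorem B below]
Let $X$ be a closed hyperbolic surface covering a triangle orbifold of type $(2,4,r)$ or $(2,6,r)$. Then every closed hyperbolic surface isospectral to $X$ is commensurable with $X$.
\end{Thrm}

Many classical surfaces cover triangle orbifolds:
\begin{enumerate}
\item The Galois covers are the \emph{quasiplatonic} surfaces. They include the Hurwitz curves, the Fermat curves of degree at least four and all hyperbolic surfaces underlying regular maps.
\item Identifying opposite sides of the regular $4g$-gon with angle sum $2\pi$ gives a surface of genus $g$ which covers the orbifold of type $(2,4,4g)$.
\item The class is closed under finite covers, so Sunada's method can be carried out inside it.
\end{enumerate}
Only finitely many triangle groups are arithmetic \cite{Tak}, so Reid's theorem accounts for finitely many of these commensurability classes. Our first main result accounts for all but finitely many.

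\begin{ThrmA}
There is a finite set $\mathcal E$ of commensurability classes with the following property. Let $X_1$ and $X_2$ be isospectral closed hyperbolic surfaces, each of which covers a triangle orbifold. Then $X_1$ and $X_2$ are commensurable, unless both belong to classes in $\mathcal E$.
\end{ThrmA}

The second main result makes no assumption on $X_2$ and ignores multiplicities. To state it, apply an automorphism $\sigma$ of the field $\C$ to the Gram matrix of $T$. If the result is indefinite, then up to signs it is the Gram matrix of a hyperbolic triangle $T^\sigma$, which we call a \emph{conjugate} of $T$; see section~\ref{SecTriangles}. The \emph{length set} of a surface is the set of lengths of its closed geodesics, primitive or not.

\begin{ThrmB}
Let $p$ and $q$ be even, and assume that the triangle of type $(p,q,r)$ has a conjugate with angles $\frac\pi p,\frac\pi q,\theta$, where $\frac\pi r<\theta\le\frac\pi2$. Let $X_1$ be a closed hyperbolic surface covering the orbifold of type $(p,q,r)$. Then every closed hyperbolic surface with the same length set as $X_1$ is commensurable with $X_1$.
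\end{ThrmB}

Such a conjugate exists, for instance, if $r\ge7$ is prime to $3pq$ and $\frac1p+\frac1q+\frac3r<1$. We do not settle Reid's question for arbitrary surfaces, and we have not determined $\mathcal E$.

Both proofs start from the fact that the length of a hyperbolic element $\gamma$ determines the translation lengths of all its Galois conjugates $\gamma^\sigma$. Theorem A comes from the \emph{typical} ratio of these two lengths, which is a Lyapunov exponent. Exponents of this kind were computed for triangle groups by Bouw and M\"oller \cite{BM}, and Kappes and M\"oller \cite{KaM} used them to separate commensurability classes of ball quotients. Theorem B comes from the \emph{largest} ratio. We find it with an optimal Lipschitz map, in the manner of Thurston \cite{Thu} and Gu\'eritaud--Kassel \cite{GK}; Lipschitz maps between Galois conjugates also appear in \cite{BCDT}.

\begin{Outline}
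Sections 2 and 3 collect facts on Galois conjugates of surface groups and of triangles. In section 4 we read off the Lyapunov exponents from the spectrum, and in section 5 we show that they almost always determine the triangle. Section 6 identifies the geodesics with the largest ratio, and section 7 describes those which come within a bounded amount of it. Theorems A and B are proved in section 8. Section 9 contains an example, and section 10 discusses what remains open.
\end{Outline}

\section{Lengths and Galois Conjugation}

\noindent We take for $\Hp$ the upper half-plane, with base point $o=i$ and isometry group $\PGL(2,\R)$. If $g\in\PSL(2,\C)$ has a lift with eigenvalues $\mu^{\pm1}$, where $|\mu|\ge1$, we set
\[
\ell(g)=2\log|\mu|,\qquad |g|=2\log\|g\|,
\]
using the operator norm. For real $g$ these are the translation length and the distance $d(o,go)$.

A \emph{surface group} is a torsion-free cocompact lattice $\Gamma\subset\PSL(2,\R)$. Distinct axes of elements of $\Gamma$ have no common endpoint, and the stabiliser of an axis is infinite cyclic. By theorems of Huber \cite[chapter 9]{Bus}, isospectral surfaces have the same lengths of primitive closed geodesics, counted with multiplicity, and the number of oriented ones of length at most $R$ is asymptotic to $e^R/R$.

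For $\sigma\in\Aut(\C)$ let $\gamma^\sigma$ be obtained by applying $\sigma$ to the entries of $\gamma$, and put $\ell^\sigma(\gamma)=\ell(\gamma^\sigma)$. For hyperbolic $\gamma\in\PSL(2,\R)$ we have
\begin{equation}\label{EqDetermined}
\tr^2\gamma^\sigma=\sigma\bigl(4\cosh^2(\ell(\gamma)/2)\bigr).
\end{equation}
Hence $\ell^\sigma(\gamma)$ depends only on $\sigma$ and on the number $\ell(\gamma)$.

The next lemma is a simple case of a result of Abels, Margulis and Soifer \cite{AMS}.

\begin{Lemma}\label{LemAMS}
Let $\Gamma$ be a surface group and $\varrho\colon\Gamma\to\PSL(2,\C)$ a homomorphism with Zariski-dense image. There is a finite set $F\subset\Gamma$ such that for every $g\in\Gamma$ some $h\in F$ satisfies
\[
\ell(gh)=|g|+O(1),\qquad \ell(\varrho(gh))=|\varrho(g)|+O(1).
\]
\end{Lemma}

\begin{proof}
The identity component of the Zariski closure of the graph of $\varrho$ is irreducible and maps onto both factors $\PSL(2,\C)$. So for any complex matrices $x,y$ of norm one there is $h\in\Gamma$ with $\tr(xh)\ne0$ and $\tr(y\varrho(h))\ne0$. By compactness $h$ can be taken from a finite set, with both traces bounded away from zero. Applying this to $g/\|g\|$ and $\varrho(g)/\|\varrho(g)\|$ gives the lower bounds. The upper bounds follow from $\ell(\cdot)\le|\cdot|$.
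\end{proof}

\section{Conjugate Triangles}\label{SecTriangles}

\noindent Let $T$ be the triangle of type $(p_1,p_2,p_3)$, let $W$ be its reflection group and $\Delta\subset W$ its triangle group, and put $v=(\frac1{p_1},\frac1{p_2},\frac1{p_3})$. An automorphism $\sigma$ of $\C$ acts on roots of unity by $\zeta\mapsto\zeta^k$ for some $k\in\widehat\Z^\times$, and every such $k$ occurs. The vector $kv$ is well defined modulo $2\Z^3$.

Let $\Lambda\subset\Z^3$ be the lattice of vectors with even coordinate sum, and define
\[
\varphi(x)=\max\Bigl(0,\ 1-\min_{n\in\Lambda}\|x-n\|_1\Bigr),\qquad x\in\R^3.
\]
This function is continuous and $\Lambda$-periodic, and it is positive on a disjoint union of open octahedra centred at the points of $\Lambda$. The area of $T$ is $\pi\varphi(v)$. The following description is known, compare \cite{Tak,CW,McM}.

\begin{Lemma}\label{LemConjugate}
Let $\sigma$ and $k$ be as above.
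\begin{enumerate}
\item If $\varphi(kv)=0$, then $\ell^\sigma$ vanishes on $\Delta$.
\item If $\|kv-n\|_1<1$ with $n\in\Lambda$, let $T^\sigma$ be the hyperbolic triangle with angles $\pi|k/p_i-n_i|$. It has area $\pi\varphi(kv)$. Sending the reflections in the sides of $T$ to those in the sides of $T^\sigma$ defines a homomorphism $\varrho_\sigma\colon W\to\PGL(2,\R)$ with Zariski-dense image, and $\ell^\sigma(\gamma)=\ell(\varrho_\sigma(\gamma))$ for $\gamma\in\Delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $G(x)$ be the symmetric $3\times3$ matrix with diagonal entries $1$ and off-diagonal entries $-\cos\pi x_i$. In the hyperboloid model $W$ is generated by the reflections in the basis vectors of $\R^3$ with respect to the form $G(v)$, and the trace of $\gamma\in\Delta$ on $\R^3$ is $\tr^2\gamma-1$. Applying $\sigma$ gives the reflection group of $G(kv)$. This matrix is nonsingular and its principal $2\times2$ minors are positive, so it is definite unless its determinant is negative. Now
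\[
\det G(x)=-\bigl(\cos\pi x_3+\cos\pi(x_1+x_2)\bigr)\bigl(\cos\pi x_3+\cos\pi(x_1-x_2)\bigr).
\]
Both $\det G$ and $\varphi$ are invariant under $\Lambda$, permutations and sign changes, so to compare them we may assume $0\le x_2\le x_1\le\frac12$ and $0\le x_3\le1$. A negative determinant then means $x_3<1-x_1-x_2$ or $x_3>1-x_1+x_2$. Thus $x$ lies in the octahedron around $(0,0,0)$ or in that around $(1,0,1)$. In case (i), therefore, $G(kv)$ is definite and $\sigma(\tr^2\gamma)\in[0,4]$.

In case (ii), none or two of the $n_i$ are odd. Changing the sign of at most one basis vector turns $G(kv)$ into the Gram matrix of $T^\sigma$. So $\varrho_\sigma$ is the Galois conjugate of the representation of $W$ on $\R^3$. It is therefore Zariski-dense, and $\tr^2\varrho_\sigma(\gamma)=\sigma(\tr^2\gamma)$.
\end{proof}

\section{Lyapunov Exponents}

\noindent We keep this notation. Densities of sets of primitive closed geodesics refer to the ordering by length.

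\begin{Proposition}\label{PropLyapunov}
Let $\Gamma\subset\Delta$ be a surface group, let $\lambda=\varphi(kv)/\varphi(v)$ and let $\varepsilon>0$. Among the primitive closed geodesics of $X=\Gamma\backslash\Hp$,
\begin{enumerate}
\item those with $\ell^\sigma>(\lambda+\varepsilon)\ell$ have density zero;
\item those with $\ell^\sigma>(\lambda-\varepsilon)\ell$ do not have density zero.
\end{enumerate}
In particular $\lambda$ is determined by $\sigma$ and the spectrum of $X$.
\end{Proposition}

\begin{proof}
The last sentence follows from (i), (ii) and \eqref{EqDetermined}. By Lemma~\ref{LemConjugate} we may assume $\lambda>0$.

Following Cohen and Wolfart \cite{CW}, give $T^\sigma$ the orientation of $T$ and let $\Phi\colon T\to T^\sigma$ be the conformal map which matches the vertices. The rule $\Phi(wz)=\varrho_\sigma(w)\Phi(z)$ extends it to a continuous map $\Hp\to\Hp$. This map is holomorphic by Morera's theorem, hence $1$-Lipschitz by the Schwarz Lemma. Its hyperbolic Jacobian $J$ is $W$-invariant, with mean value $\operatorname{area}T^\sigma/\operatorname{area}T=\lambda$.

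For a unit tangent vector $\xi$ with geodesic $(\xi_t)$ put $a_t(\xi)=d(\Phi(\xi_0),\Phi(\xi_t))$. This is a continuous subadditive cocycle over the geodesic flow of $X$. By Kingman's theorem $a_t/t$ converges almost everywhere and in the mean to a constant $\lambda'$. Since $\Phi$ is Lipschitz, the convergence depends only on the forward endpoint of $\xi$. So it holds for almost every direction at $o$.

To compute $\lambda'$, use the disc model for the target. The function $u=-\log(1-|\Phi|^2)$ differs from $d(\Phi(o),\Phi)$ by a bounded amount, and its hyperbolic Laplacian is $J$. Its mean $M(R)$ over the circle of radius $R$ around $o$ satisfies, by Green's formula,
\[
2\pi\sinh R\cdot M'(R)=\int_{B(o,R)}J.
\]
Large discs equidistribute in $X$, so $M'(R)\to\lambda$. By bounded convergence $M(R)/R\to\lambda'$. Hence $\lambda'=\lambda$.

(i) Fix $t$ such that $a_t/t$ has mean value less than $\lambda+\varepsilon/2$. By subadditivity, $\ell^\sigma(\gamma)/\ell(\gamma)$ is at most the average of $a_t/t$ along the closed geodesic of $\gamma$. Closed geodesics equidistribute with respect to the Liouville measure \cite{Bow}. Since that measure is ergodic, the average of a continuous function along a closed geodesic is within $\varepsilon/2$ of its mean value, outside a set of geodesics of density zero.

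(ii) For large $R$, at least half of the directions at $o$ satisfy $a_R\ge(\lambda-\varepsilon/2)R$. Every translate of a compact fundamental domain meets the circle of radius $R$ in a set of bounded length. So there are $\gg e^R$ elements $g\in\Gamma$ with
\[
|g|=R+O(1),\qquad|\varrho_\sigma(g)|\ge(\lambda-\varepsilon/2)R-O(1).
\]
Lemma~\ref{LemAMS} turns them into $\gg e^R$ elements $\gamma=gh$ for which $\ell^\sigma(\gamma)>(\lambda-\varepsilon)\ell(\gamma)$ and both $\ell(\gamma)$ and $|\gamma|$ equal $R+O(1)$. Their axes pass within bounded distance of $o$, so a conjugacy class contains only $O(R)$ of them. This gives $\gg e^R/R$ closed geodesics of length $R+O(1)$. Only $o(e^R/R)$ of these are imprimitive.
\end{proof}

\section{Recovering a Triangle from its Exponents}

\noindent We regard types as unordered. A type is \emph{reduced} if its entries are distinct and it is not of the form $(2,n,2n)$ or $(3,n,3n)$. There are inclusions
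\begin{gather*}
\Delta(n,n,m)\subset\Delta(2,n,2m),\qquad\Delta(2,n,2n)\subset\Delta(2,3,2n),\\
\Delta(3,n,3n)\subset\Delta(2,3,3n)
\end{gather*}
of indices $2$, $3$ and $4$, see \cite{Sin}. The covolumes of triangle groups are bounded below, so every triangle group has finite index in one of reduced type.

\begin{Proposition}\label{PropFinite}
There are only finitely many pairs of distinct reduced types whose vectors $v,\tilde v$ satisfy
\begin{equation}\label{EqSameExponents}
\frac{\varphi(kv)}{\varphi(v)}=\frac{\varphi(k\tilde v)}{\varphi(\tilde v)}\qquad\text{for all }k\in\widehat\Z^\times.
\end{equation}
\end{Proposition}

We first prove a version with a real parameter in place of $k$. A \emph{splitting} $v=w+x$ is obtained by declaring each coordinate of $v$ either \emph{fixed} or \emph{moving}. The vector $w$ retains the fixed coordinates, $x$ retains the moving ones, and their other entries are zero.

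\begin{Lemma}\label{LemLines}
Let $v=w+x$ and $\tilde v=\tilde w+\tilde x$ be splittings for two reduced types, with $x,\tilde x$ not both zero. Put $f(t)=\varphi(w+tx)$ and $\tilde f(t)=\varphi(\tilde w+t\tilde x)$. If $f/f(0)=\tilde f/\tilde f(0)$, then the types are equal.
\end{Lemma}

\begin{proof}
For small $t\ge0$ we have $f(t)=A-st$, where $1-A$ is the sum of the fixed coordinates and $s$ that of the moving ones. We mark the corresponding quantities for $\tilde f$ by a tilde. Then $s/A=\tilde s/\tilde A$, so both $x$ and $\tilde x$ are nonzero.

Where $f$ is positive, it has a corner precisely when a moving coordinate of $w+tx$ is an integer. Let $t_*>0$ be the first such corner and $j$ the amount by which the slope drops there. Then $t_*$, $j/A$ and $f(t_*)/A$ are the same for both functions.

Let $a$ be the largest moving coordinate. At $t=1/a$ the point $w+tx$ has coordinates $1,y,z$ with $0<y,z<1$, so $f(1/a)=|y-z|$. There are two cases.
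\begin{itemize}
\item In the \emph{ordinary} case $y\ne z$. Then $t_*=1/a$ and $j=2a$.
\item In the \emph{special} case $y=z$. The entries of the type are distinct, so exactly one of $y,z$ is a fixed coordinate, say $1/p$, and the type is $(p,n,pn)$ with $n=1/a$. As it is reduced, $p\ge4$. Hence $f(2/a)=1-3/p>0$, so that $t_*=2/a$ and $j=2a$.
\end{itemize}

If both splittings are ordinary, we obtain in turn that $a$, $A$, $s$ and $|y-z|$ agree. If $s=a$, then $v=(a,y,z)$ up to order, with $y+z=1-A$. If $A=1$, then $v=(a,ay,az)$ with $y+z=s/a-1$. Otherwise $v=(a,s-a,1-A)$. In each case the type is determined.

If both are special, then $a=\tilde a$ and $A=\tilde A$, which determine $n$ and $p$.

Finally suppose that the first is special and the second ordinary. Then $\tilde a=a/2$ and $\tilde A=A/2<\frac12$. So $\tilde v$ has two fixed coordinates, and $\tilde s/\tilde A=\tilde a/\tilde A=a/A$. This contradicts $s=a+a/p$.
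\end{proof}

To pass from $k$ to $t$ we use the equidistribution of roots of unity, which was applied to conjugate triangles in \cite{McM}.

\begin{proof}[Proof of Proposition \ref{PropFinite}]
Suppose there are infinitely many different pairs $(v_i,\tilde v_i)$. After passing to a subsequence, each of the six coordinates is either constant or tends to zero. This defines splittings $v_i=w+x_i$ and $\tilde v_i=\tilde w+\tilde x_i$, where the vectors $u_i=(x_i,\tilde x_i)\in\Q^6$ are nonzero and tend to zero. Let $V\subset\R^6$ be a rational subspace of least dimension containing infinitely many $u_i$, and discard the other $u_i$. Let $N$ be twice the product of the constant entries of the two types, and let $U\subset\widehat\Z^\times$ be the group of $k\equiv1\bmod N$. For $k\in U$ we have $kw\equiv w$ and $k\tilde w\equiv\tilde w$ modulo $2\Z^3$.

We claim that the orbits $Uu_i$ equidistribute in the torus $V/(V\cap2\Z^6)$. A nontrivial character of this torus has the form $u\mapsto\exp(\pi\sqrt{-1}\,n\cdot u)$, with $n\in\Z^6$ not orthogonal to $V$. By the minimality of $V$ we have $n\cdot u_i\ne0$ for large $i$, and $n\cdot u_i\to0$. So the value $\zeta_i$ of the character at $u_i$ is a root of unity whose order tends to infinity. The average of $\zeta_i^k$ over $U$ is the trace of $\zeta_i$ from $\Q(\mu_N,\zeta_i)$ to $\Q(\mu_N)$, divided by the degree of this extension. Descending one prime at a time shows that the trace is zero or a root of unity. Hence the average tends to zero, and the claim follows from Weyl's criterion.

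Since $\varphi(w)$ and $\varphi(\tilde w)$ are positive, we may now pass to the limit in \eqref{EqSameExponents}. We find
\[
\frac{\varphi(w+x)}{\varphi(w)}=\frac{\varphi(\tilde w+\tilde x)}{\varphi(\tilde w)}\qquad\text{for all }(x,\tilde x)\in V.
\]
In particular this holds on the line through any $u_i$. By Lemma~\ref{LemLines} the two types of the $i$-th pair are equal, a contradiction.
\end{proof}

\section{A Stretch Map}\label{SecStretch}

\noindent We turn from typical geodesics to extremal ones.

\begin{Definition}\label{DefGap}
A surface group $\Gamma$ satisfies the \emph{gap condition} if there are $\sigma\in\Aut(\C)$ and $\kappa,c,\delta>0$ such that the \emph{deficit} $\df(\gamma)=\kappa\ell(\gamma)-\ell^\sigma(\gamma)$ has the following properties:
\begin{enumerate}
\item $\df(\gamma)\ge0$ for all $\gamma\in\Gamma$, with equality for some $\gamma\ne1$;
\item if $\df(\gamma)<\delta$, then $\df(\gamma)=0$ and $\ell(\gamma)\in c\Z$.
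\end{enumerate}
Nontrivial elements of deficit zero, their axes and their closed geodesics are called \emph{extremal}.
\end{Definition}

By \eqref{EqDetermined} this condition depends only on the length set.

\begin{Proposition}\label{PropGap}
Under the assumptions of Theorem B, every surface group $\Gamma\subset\Delta(p,q,r)$ satisfies the gap condition.
\end{Proposition}

\begin{proof}
Let $T=ABC$, with angles $\alpha=\pi/p$ at $A$ and $\beta=\pi/q$ at $B$, and let $T^\sigma=A'B'C'$ be the given conjugate. Let $c$ and $\kappa c$ be the lengths of $AB$ and $A'B'$. Since $\theta>\pi/r$, the second law of cosines gives $0<\kappa<1$.

Use Fermi coordinates $(s,y)$ along the line $L$ through $A$ and $B$, so that the metric is $\cosh^2y\,ds^2+dy^2$. Place both triangles in $y\ge0$, with $A=A'=(0,0)$, $B=(c,0)$ and $B'=(\kappa c,0)$. The map $g(s,y)=(\kappa s,\kappa y)$ is $\kappa$-Lipschitz. Let $f\colon T\to T^\sigma$ be $g$ followed by the nearest-point projection to $T^\sigma$. It is $\kappa$-Lipschitz as well.

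We claim that $f$ maps every side into the corresponding side. For $AB$ this is clear. The sides $AC$ and $A'C'$ lie on the line $\cos\alpha\tanh y=\sin\alpha\sinh s$, and $T^\sigma$ lies in the half-plane $\cos\alpha\tanh y\le\sin\alpha\sinh s$. For $(s,y)\in AC$ we have
\begin{equation}\label{EqOutside}
\cos\alpha\tanh\kappa y\ge\kappa\cos\alpha\tanh y=\kappa\sin\alpha\sinh s\ge\sin\alpha\sinh\kappa s,
\end{equation}
and the first inequality is strict if $y>0$ and $\alpha<\pi/2$. So $z=g(s,y)$ is not in the interior of that half-plane. In the hyperboloid model this says $\langle z,e_1\rangle\ge0$, where $e_1,e_2,e_3$ are the outward normals of $T^\sigma$ and $e_1$ belongs to $A'C'$. If the projection $z'$ of $z$ were not on $A'C'$, then $z$ would be a positive multiple of $z'$ plus a nonnegative combination of $e_2$ and $e_3$. But $\langle z',e_1\rangle<0$, and $\langle e_i,e_1\rangle\le0$ for $i=2,3$ because $T^\sigma$ has no obtuse angle. This is a contradiction. The side $BC$ is treated in the same way.

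Hence $f$ extends to a $\varrho_\sigma$-equivariant $\kappa$-Lipschitz map $\Hp\to\Hp$, and $\df\ge0$ on $\Delta$. As $p$ and $q$ are even, $\Delta$ contains the half-turns about $A$ and $B$, and $\varrho_\sigma$ sends them to the half-turns about $A'$ and $B'$. Their product has axis $L$ and deficit zero, and the vertices of the tiling are spaced along $L$ at distance $c$. So every element of $\Gamma$ whose axis is a $W$-translate of $L$ has deficit zero and length in $c\Z$, and such elements exist.

Next let $L'$ be any line on which $f$ multiplies all distances by exactly $\kappa$. We show that it is a $W$-translate of $L$. We may assume that it meets $T$ in a nondegenerate segment. Then $g$ stretches every tangent vector of this segment by exactly $\kappa$. Since $\cosh\kappa y<\cosh y$ for $y>0$, either the segment lies on $L$ or $s$ is constant on it. In the second case it joins a point of $AB$ to a point $P$ with $y>0$, lying on a side which makes an acute angle with $AB$. By \eqref{EqOutside} or its analogue at $B$, the point $g(P)$ is outside $T^\sigma$. The projection then strictly decreases its distance from every point of $T^\sigma$, which is a contradiction.

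Finally let $\gamma\ne1$. By the triangle inequality, two points at distance $R$ on its axis have images under $f$ at distance at least $\kappa R-\lceil R/\ell(\gamma)\rceil\df(\gamma)$. So if $\df(\gamma_n)\to0$, every limit of tangent vectors to the closed geodesics of the $\gamma_n$ is tangent to the image of a $W$-translate of $L$. These images are finitely many closed geodesics. A closed geodesic whose tangent vectors all lie sufficiently near to them coincides with one of them. This proves (ii).
\end{proof}

\section{Geodesics of Bounded Deficit}

\noindent No stretch map is available for the second surface in Theorem B. We replace it by an extremal norm in the sense of Rota and Strang \cite{RS}.

\begin{Proposition}\label{PropStructure}
Let $\Gamma$ be a surface group satisfying the gap condition.
\begin{enumerate}
\item There are only finitely many primitive extremal closed geodesics.
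\item For every $K>0$ there are $r_0$ and a finite set $S\subset\Gamma$ such that every $\gamma\in\Gamma$ with $\df(\gamma)\le K$ is conjugate to a product
\[
b_1^{k_1}h_1\cdots b_r^{k_r}h_r,
\]
where $r\le r_0$, $k_j\in\Z$, $b_j,h_j\in S$, and the $b_j$ are extremal.
\end{enumerate}
\end{Proposition}

\begin{proof}
Lemma~\ref{LemAMS} and $\df\ge0$ give $|g^\sigma|\le\kappa|g|+O(1)$ for $g\in\Gamma$. Therefore
\[
N_x(v)=\sup_{g\in\Gamma}\,e^{-\kappa d(x,go)/2}\,\|(g^\sigma)^{-1}v\|
\]
defines a norm on $\C^2$ for each $x\in\Hp$. These norms satisfy
\begin{equation}\label{EqNorms}
N_{gx}(g^\sigma v)=N_x(v),\qquad N_y(v)\le e^{\kappa d(x,y)/2}N_x(v).
\end{equation}
In particular $(g^\sigma)^{-1}$ has operator norm at most $e^{\kappa d(x,gx)/2}$ for $N_x$. We shall use the following consequence of compactness:
\begin{itemize}
\item[$(*)$] If $A_n$ are bounded $2\times2$ matrices, $v\ne0$, and $A_nv-\mu_nv\to0$ with $|\mu_n|=1$, then the spectral radius of $A_n$ is at least $1-o(1)$.
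\end{itemize}

(i) Otherwise there are extremal elements $\gamma_i$ with distinct axes passing through points $x_i$, such that the $x_i$ and the oriented axes converge. Put $\ell_i=\ell(\gamma_i)\in c\Z$. We may assume that unit vectors $v_i$ on the contracting eigenlines of $\gamma_i^\sigma$ converge too. For $m\ge1$ the matrix $e^{-\kappa m\ell_i/2}(\gamma_i^\sigma)^{-m}$ has norm at most one for $N_{x_i}$ and multiplies $v_i$ by a scalar of modulus one. Applying $(*)$ to products of two such matrices gives
\[
\ell^\sigma(\gamma_i^m\gamma_j^m)\ge\kappa m(\ell_i+\ell_j)-o(1)
\]
as $i,j\to\infty$, uniformly in $m$. On the other hand, let $P_i$ be the spectral projection onto the expanding eigenline of $\gamma_i$. Then
\[
\lim_{m\to\infty}\bigl(\ell(\gamma_i^m\gamma_j^m)-m(\ell_i+\ell_j)\bigr)=2\log|\tr P_iP_j|.
\]
The number $\tr P_iP_j$ tends to $1$. For $i\ne j$ it differs from $1$, since the axes have no common endpoint. So for large $i\ne j$ and then large $m$, the element $\gamma_i^m\gamma_j^m$ has deficit less than $\delta$ and length outside $c\Z$. This contradicts the gap condition.

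(ii) Let $M$ be the set of unit vectors on $\Gamma\backslash\Hp$ tangent to extremal closed geodesics. By (i) it is a finite union of periodic orbits. Let $U$ be an open neighbourhood of $M$.

Let $\gamma\ne1$ with $\df(\gamma)\le K$. Let $(x_t)$ be its axis, parametrised so that $\gamma x_t=x_{t+\ell(\gamma)}$, and let $v$ be an eigenvector of $\gamma^\sigma$ for an eigenvalue of modulus at most one. By \eqref{EqNorms} the function
\[
E(t)=\kappa t-2\log N_{x_t}(v)
\]
is nondecreasing, and $E(\ell(\gamma))-E(0)=\df(\gamma)\le K$. We claim that the number of integers $t\in[0,\ell(\gamma)]$ with $\dot x_t\notin U$ is bounded in terms of $K$ and $U$.

Suppose not. The pairs $z_t=(\dot x_t,[v])$ define points of the compact space $\Gamma\backslash(T^1\Hp\times\mathbb P^1(\C))$, where $\Gamma$ acts on the second factor through $\sigma$. By the pigeonhole principle we find a sequence of elements $\gamma$, suitably conjugated, together with times $s<t$ and elements $g\in\Gamma$, such that
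\[
t-s\to\infty,\qquad E(t)-E(s)\to0,\qquad z_s\to z,\qquad g^{-1}z_t\to z.
\]
Here the tangent vector of $z$ projects to the complement of $U$. By the closing lemma $\ell(g)=t-s+o(1)$, and the axes of the $g$ converge to the geodesic of $z$. By \eqref{EqNorms} the matrices $A=e^{-\kappa(t-s)/2}(g^\sigma)^{-1}$ are bounded, and
\[
N_{x_s}(Av)=e^{-\kappa(t-s)/2}N_{gx_s}(v)=(1+o(1))N_{x_s}(v).
\]
The lines of $v$ and of $Av$ have the same limit. So $(*)$ gives $\df(g)\to0$, and $g$ is eventually extremal. Then the tangent vector of $z$ projects to $M$, a contradiction.

Choose $U$ so small that a geodesic whose tangent vectors at consecutive integer times lie over $U$ stays, during that time, within distance one of a single extremal axis. By the claim, a period of the axis of $\gamma$ consists of boundedly many such stretches, separated by segments of bounded length. Each stretch contributes a power of one of finitely many extremal elements, and what lies between these powers belongs to a finite set.
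\end{proof}

\section{Commensurability}

\noindent Theorem A now follows at once.

\begin{proof}[Proof of Theorem A]
Let $\mathcal E$ consist of the classes of the types which occur in the finitely many pairs of Proposition~\ref{PropFinite}. Both $X_1$ and $X_2$ cover orbifolds of reduced type. By Proposition~\ref{PropLyapunov}, applied to every $\sigma$, these types satisfy \eqref{EqSameExponents}. So either they are equal, and $X_1$ and $X_2$ are commensurable, or both classes lie in $\mathcal E$.
\end{proof}

For Theorem B we need a lemma on traces. Put $Z(X)=\diag(X,X^{-1})$, and call a matrix \emph{full} if none of its entries is zero. For $\alpha\in\Q^3$ let $X^\alpha$ be the monomial in $X_1,X_2,X_3$ with exponent $\alpha$, and let $e_1,e_2,e_3$ now denote the standard basis of $\Q^3$.

\begin{Lemma}\label{LemTraces}
Let $G_1,G_2,G_3,H_1,\dots,H_r\in\SL(2,\R)$ be full and let $\alpha_1,\dots,\alpha_r\in\Q^3$ be nonzero. Assume that
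\begin{equation}\label{EqTraces}
\tr\prod_{i=1}^3Z(X_i)G_i=\tr\prod_{j=1}^rZ(X^{\alpha_j})H_j .
\end{equation}
Then $r=3$, and up to signs and order the $\alpha_j$ are $e_1,e_2,e_3$. If $\alpha_j=e_j$ for all $j$, there are diagonal matrices $E_1,E_2,E_3\in\GL(2,\R)$ with $H_i=E_iG_iE_{i+1}^{-1}$, the indices being taken modulo three.
\end{Lemma}

\begin{proof}
Expand the right hand side as a sum over the choices of one diagonal entry from each factor $Z$. All coefficients in this sum are nonzero, and a generic linear form on the exponents is maximised by exactly one choice. So the Newton polytope is the Minkowski sum of the segments $[-\alpha_j,\alpha_j]$. The same reasoning applies to each entry of a subproduct which begins and ends with a full matrix.

The Newton polytope of the left hand side is the cube $[-1,1]^3$. Hence every $\alpha_j$ is a multiple of some $e_i$; call $i$ the \emph{colour} of the factor $Z(X^{\alpha_j})$. Conjugation by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ inverts $Z$, and multiplication by this matrix preserves fullness. So we may assume that all the multiples are positive. Those of each colour then add up to one.

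Compare the coefficients of $X_1$ in the ring $\C[X_2^{\pm1/N},X_3^{\pm1/N}]$, where $N$ is a common denominator. On the left we find a monomial times
\[
(aX_2^2+b)X_3^2+(a'X_2^2+b'),\qquad aba'b'\ne0,\quad ab'\ne a'b,
\]
where the last inequality holds because $G_2$ is invertible. This is irreducible by Eisenstein's criterion, since $a'X_2^2+b'$ is square-free and prime to $aX_2^2+b$. On the right we find a product with one factor for each gap between cyclically consecutive matrices $Z$ of colour $1$, namely the upper left entry of the product of the matrices in that gap. If the gap contains a factor $Z$, this entry is not a monomial. So only one gap does, and the factors of colour $1$ are cyclically consecutive. The same holds for the other colours.

After a cyclic permutation the right hand side is $\tr(BR)$, where
\[
B=Z(X_1^{\beta_1})H_1\cdots H_{s-1}Z(X_1^{\beta_s})
\]
and $R$ depends only on $X_2$ and $X_3$. The coefficients of the four monomials $X_2^{\pm1}X_3^{\pm1}$ in $R$ are nonzero multiples of $H_s\epsilon H_r$, with $\epsilon$ running through the four matrix units. They form a basis of the matrix algebra. Since the left hand side of \eqref{EqTraces} involves $X_1$ only with exponents $\pm1$, so does $B$. But if $s\ge2$, the upper right entry of $B$ has degree $1-2\beta_s\in(-1,1)$. So $s=1$, and likewise for the other colours.

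Now let $\alpha_j=e_j$, and let $R_i(a,b)$ be the quotient of the $(a,b)$ entries of $H_i$ and $G_i$. Comparing coefficients gives $R_1(a,b)R_2(b,c)R_3(c,a)=1$ for all indices $a,b,c$. Put $E_1(a)=R_3(1,a)^{-1}$ and $E_2(b)=R_2(b,1)$. Then $R_1(a,b)=E_1(a)/E_2(b)$. It follows that $E_2(b)/R_2(b,c)=R_3(c,a)E_1(a)$, so this number depends only on $c$; call it $E_3(c)$. These are the diagonal entries of the required matrices.
\end{proof}

We shall also use two known theorems. The first is due to Laurent \cite{Lau}: the intersection of a closed subvariety of $(\C^\times)^n$ with a finitely generated subgroup is a finite union of cosets of subgroups. The second is due to B.~H.~Neumann \cite{Neu}: if a group is a finite union of cosets of subgroups, then one of these subgroups has finite index.

\begin{proof}[Proof of Theorem B]
Let $\Gamma_1$ and $\Gamma_2$ be the groups of the two surfaces. By Proposition~\ref{PropGap} and the equality of the length sets, both satisfy the gap condition with the same $\sigma,\kappa,c,\delta$. By Proposition~\ref{PropStructure}(i), the primitive extremal elements of $\Gamma_2$ have only finitely many lengths, all in $c\Z$. Choose an extremal $a\in\Gamma_1$ whose length is a multiple of each of them. Let $a_1,a_2,a_3$ be conjugates of $a$ in $\Gamma_1$ with distinct axes $L_1,L_2,L_3$. By this choice, any conjugate of $\Gamma_2$ for which $L_i$ is an extremal axis contains $a_i$.

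Let $\mathcal C$ be the set of conjugates of $\Gamma_2$ under $\PGL(2,\R)$ for which $L_1$ and $L_2$ are extremal axes. This set is finite. Indeed, the pairs of extremal axes of $\Gamma_2$ at a given distance form finitely many $\Gamma_2$-orbits, and only finitely many isometries preserve both $L_1$ and $L_2$. We claim:
\begin{equation}\label{EqClaim}
\text{every }g\in\Gamma_1\text{ with }gL_1\ne L_3\text{ lies in a member of }\mathcal C.
\end{equation}
Granting this, $\Gamma_1$ is the union of the subgroups $\Gamma_1\cap\Gamma'$ with $\Gamma'\in\mathcal C$ and one coset of a cyclic group. By Neumann's theorem some $\Gamma_1\cap\Gamma'$ has finite index in $\Gamma_1$. It is then a lattice, so it has finite index in $\Gamma'$ as well, and the theorem follows.

To prove \eqref{EqClaim}, we lift all hyperbolic elements to matrices with positive eigenvalues and consider
\[
w(n)=a_1^{n_1}a_2^{n_2}a_3^{n_3}g,\qquad n\in\Z^3.
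\]
Choose $y_i\in\SL(2,\R)$ with $a_i=y_iZ(e^{\ell(a)/2})y_i^{-1}$. The matrices $y_1^{-1}y_2$, $y_2^{-1}y_3$ and $y_3^{-1}gy_1$ are full, because distinct axes have no common endpoint. So $\tr w(n)$ is a linear combination of the eight terms $e^{(\pm n_1\pm n_2\pm n_3)\ell(a)/2}$ with nonzero coefficients. If all $n_i$ are large, a single term dominates. This remains true after applying $\sigma$, since $\ell^\sigma(a)=\kappa\ell(a)>0$. Hence $\df(w(n))$ is bounded for such $n$.

Each of these $w(n)$ has the same length, and so the same deficit, as an element of $\Gamma_2$. By Proposition~\ref{PropStructure}(ii), one of finitely many equations
\[
\tr w(n)=\pm\tr\bigl(b_1^{k_1}h_1\cdots b_r^{k_r}h_r\bigr)
\]
then has a solution $k\in\Z^r$. Here $b_j,h_j\in\Gamma_2$ and the $b_j$ are extremal. By Laurent's theorem the solutions $(n,k)$ of each equation form a finite union of cosets in $\Z^{3+r}$. Their projections to $\Z^3$ cover all $n$ with large coordinates, so one projection is a coset of finite index. We may therefore restrict to $n=n^0+dm$ with $m\in\Z^3$, for some $n^0$ and some $d\ge1$, and take the $k_j$ to be affine functions of $m$ with integer coefficients.

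Absorb the sign and the constant terms of the $k_j$ into the $h_j$. Delete the powers with $k_j=0$. Whenever $b_j$ and $h_jb_{j+1}h_j^{-1}$ have the same axis, with indices read cyclically, merge the two powers into a single power of an extremal element. Repeat this as long as possible. At least three powers remain, because the left hand side depends on three independent linear forms in $m$.

Now diagonalise the $b_j$ and put $X_i=e^{dm_i\ell(a)/2}$. All the lengths involved lie in $c\Z$, and distinct real exponential functions on $\Z^3$ are linearly independent. So we obtain an identity \eqref{EqTraces} with full matrices $H_j$ and with
\[
G_1=y_1^{-1}a_1^{n^0_1}y_2,\qquad G_2=y_2^{-1}a_2^{n^0_2}y_3,\qquad G_3=y_3^{-1}a_3^{n^0_3}gy_1.
\]
By Lemma~\ref{LemTraces} we have $r=3$. Permute the word in $\Gamma_2$ cyclically, invert it if necessary, and choose the order of the eigenvalues of each $b_j$ so that $\alpha_j=e_j$. Then $H_i=E_iG_iE_{i+1}^{-1}$ with diagonal $E_i$.

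Let $y$ be the matrix used to diagonalise $b_1$, and let $I$ be the imaginary axis. By construction $yI$, $yH_1I$ and $yH_1H_2I$ are extremal axes of $\Gamma_2$, and $yH_1H_2H_3y^{-1}\in\Gamma_2$. Put $x=yE_1y_1^{-1}$ and $\Gamma'=x^{-1}\Gamma_2x$. Diagonal matrices preserve $I$, so
\[
L_1,\qquad a_1^{n^0_1}L_2,\qquad a_1^{n^0_1}a_2^{n^0_2}L_3
\]
are extremal axes of $\Gamma'$, and $w(n^0)\in\Gamma'$. The first axis shows that $a_1\in\Gamma'$. Then $L_2$ is extremal, so $a_2\in\Gamma'$ and $\Gamma'\in\mathcal C$. In the same way $a_3\in\Gamma'$. Hence $g\in\Gamma'$, which proves \eqref{EqClaim}.
\end{proof}

It remains to deduce the statement on the types $(2,q,r)$ with $q\in\{4,6\}$ from the introduction. If $\Delta(2,q,r)$ is arithmetic, Reid's theorem applies. Otherwise Takeuchi's criterion \cite[Theorem 1]{Tak} provides a $\sigma$ which moves $\cos^2(\pi/r)$ and for which the conjugate Gram matrix is indefinite. The triangle $T^\sigma$ has a right angle, so its other angles are acute. Since $\cos^2(\pi/q)$ is rational, the second angle is $\pi/q$. The third is a multiple of $\pi/r$ different from $\pi/r$. So Theorem B applies.

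\section{An Example}

\noindent The groups $\Delta(2,4,9)$ and $\Delta(2,6,9)$ have the same invariant trace field $\Q(\cos\frac{2\pi}9)$. Each of the two triangles has exactly one conjugate other than itself, and in both cases it belongs to $k=7$ and has third angle $2\pi/9$. So neither the trace field nor the set of its embeddings at which the group is unbounded tells the two classes apart. The exponents of Proposition~\ref{PropLyapunov} do, for they are
\[
\frac{\frac14-\frac29}{\frac14-\frac19}=\frac15\qquad\text{and}\qquad\frac{\frac13-\frac29}{\frac13-\frac19}=\frac12.
\]
Theorem B applies to both groups as well. For the first, the constants of section~\ref{SecStretch} are given by
\[
\cosh c=\sqrt2\cos\tfrac\pi9,\qquad\cosh\kappa c=\sqrt2\cos\tfrac{2\pi}9.
\]
A surface covering this orbifold is tiled by regular right-angled nonagons, and its extremal closed geodesics are those which run along the edges of the tiling.

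\section{Concluding Remarks}

\begin{Remark}
The set $\mathcal E$ comes from a compactness argument, and we know of no class which has to be excluded in Theorem A. Even a solution of \eqref{EqSameExponents} need not be an exception. For instance, two arithmetic triangle groups with the same invariant trace field always solve it, and for them Reid's theorem gives the conclusion.
\end{Remark}

\begin{Remark}
The parity assumption in Theorem B is used only in Proposition~\ref{PropGap}. If $p$ is odd, the line through $AB$ continues beyond $A$ along a copy of $AC$, and $f$ no longer stretches it maximally. Sections 7 and 8 apply to every surface group which satisfies the gap condition. We do not know whether every non-arithmetic surface group does, even among the subgroups of triangle groups. A positive answer, together with Reid's theorem, would settle Reid's question for all closed surfaces.
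\end{Remark}

\end{document}
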